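\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathcal F_{\mathbf d}}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\pp}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{pr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\title{Statistics for $a$-numbers of cyclic covers and the proportion of ordinary curves}
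\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the $a$-number for cyclic covers of the projective line of degree $m$ with totally ramified branch points. The base field is $\F_q$, where $q$ is a fixed and sufficiently large power of a prime $p>m$, and the genus tends to infinity. The kernel of the Cartier operator is described by $\lfloor m/2\rfloor$ vector bundles of rank $p-1$, and we prove that these become independent and equidistributed. As a consequence, the proportion of ordinary covers tends to an explicit finite product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Jacobian of a curve $C$ in characteristic $p$ has invariants with no counterpart in characteristic zero. One of the most accessible is the {\em $a$-number} $a(C)$, the dimension of the kernel of the Cartier operator on regular differentials. It vanishes exactly when $C$ is {\em ordinary}. Over a finite field, this means that the middle coefficient of the numerator of the zeta function is prime to $p$.

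It is natural to ask how often this happens in a family. If the genus is fixed and the field grows, the Lang--Weil estimate reduces the question to the generic member. If the field is fixed and the genus grows, the non-ordinary locus is typically a hypersurface of growing degree, and its dimension says little about its number of points. In this regime the number of points on a random curve is well understood for many families, starting with the work of Kurlberg and Rudnick \cite{KR}, because it is a sum of independent local contributions. The $a$-number of a tame cover has no such description.

Cais, Ellenberg and Zureick-Brown \cite{CEZB} raised the problem of finding the limiting proportion of ordinary curves in such families. Their random Dieudonn\'e modules are ordinary with probability $\prod_{i\ge1}(1-q^{1-2i})$, but their computations indicated that hyperelliptic curves over $\F_3$ do not follow this law. Sankar \cite{San} found the limit for Artin--Schreier curves, and for superelliptic curves of prime degree in characteristic $2$. Garton, Thunder and Weir \cite{GTW} found the distribution of $a$-numbers of hyperelliptic curves in characteristic $3$, where the ordinary proportion is $1-q^{-1}$. Here we treat cyclic covers of any degree $m<p$. When $m\geq3$ the Cartier operator has several eigenspaces to act on, and one has to understand them jointly.

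Fix a prime $p$, a power $q$ of $p$, and an integer $m$ with $2\le m<p$. Let $\mathbf d=(d_c)$ be a tuple of non-negative integers, indexed by the integers $0<c<m$ prime to $m$, and put $d=\sum d_c$. We assume that $\sum cd_c$ is either divisible by $m$ or prime to $m$. Let $\FF$ be the family of covers
\[
C:\ y^m=\prod_c f_c(x)^c,
\]
where the $f_c\in\F_q[x]$ are monic, square-free, pairwise coprime, and of degree $d_c$. The roots of $f_c$ are branch points, and we say that they have {\em color} $c$. If $m\nmid\sum cd_c$, then $\infty$ is one more branch point, of color $-\sum cd_c \bmod m$. For $m$ prime, every Kummer cover of degree $m$ is a twist of a member of one of these families.

Writing $\{\cdot\}$ for the fractional part and $c_i$ for the colors of the branch points, set
\[
e_j=\sum_i\{jc_i/m\}.
\]
It is well known that $\FF$ can contain an ordinary curve only if
\begin{equation}\label{signature}
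e_{pj}=e_j\quad\text{for all } j.
\end{equation}
(See \cite{Bouw} for this condition and for results on generic covers.) It holds for every $\mathbf d$ when $p\equiv1\pmod m$. Our results are as follows.

\begin{thm}\label{ordinary}
There are constants $q_0$ and $\delta>0$, depending only on $p$, with the following property. If $q\ge q_0$ and \eqref{signature} holds, then the proportion of ordinary curves in $\FF$ is
\[
\begin{cases}
\displaystyle\prod_{i=1}^{p-2}(1-q^{-i})^{(m-1)/2}+O(q^{-\delta d}) & m\text{ odd},\\[3ex]
\displaystyle\prod_{i=1}^{p-2}(1-q^{-i})^{(m-2)/2}\prod_{i=1}^{(p-1)/2}(1-q^{1-2i})+O(q^{-\delta d}) & m\text{ even}.
\end{cases}
\]
The implied constant depends only on $q$.
\end{thm}

For example, over a large field of characteristic $7$ a cyclic trigonal curve is ordinary with limiting probability $(1-q^{-1})(1-q^{-2})\cdots(1-q^{-5})$.

In Section \ref{basic} we attach to $C$ vector bundles $E_j$ on $\PP^1$, of rank $p-1$ and degree $e_{pj}-e_j$. If $m$ is even, $E_{m/2}$ is symplectic. With the notation $\|\bigoplus\OO(n_i)\|=\sum|n_i|$, we will see that
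\begin{equation}\label{aformula}
a(C)=\sum_{1\le j<m/2}\|E_j\|+\tfrac12\|E_{m/2}\|,
\end{equation}
where the last term is omitted for odd $m$. For $j<m/2$, let $\nu_j$ be the probability measure on vector bundles over $\PP^1_{\F_q}$ of this rank and degree for which the mass of $E$ is proportional to $1/|\Aut E|$. Define $\nu_{m/2}$ in the same way, using symplectic bundles and their symplectic automorphisms.

\begin{thm}\label{main}
For $q\geq q_0$ and $C$ uniformly distributed in $\FF$, the law of $(E_j)_{1\le j\le m/2}$ is within $O(q^{-\delta d})$ of $\prod_j\nu_j$ in total variation. In particular, up to the same error, $a(C)$ is distributed as the right side of \eqref{aformula} for independent bundles $E_j$ with laws $\nu_j$.
\end{thm}

\begin{rem}
The constant $q_0$ is much larger than $p$, so we prove nothing over prime fields. No relation between the sizes of the $d_c$ is assumed.
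\end{rem}

As in the work of Ellenberg, Venkatesh and Westerland \cite{EVW}, the point count comes from the vanishing of cohomology in a linear range together with an exponential bound for Betti numbers. Our sheaves exist only in characteristic $p$, and we prove the vanishing by means of nearby cycles. These were used for point counting by Katz \cite[Appendix]{Hoo} and Sawin \cite{Saw}, in situations where the singular locus has large codimension. Here it has codimension one, and we gain one cohomological degree at a time by induction. The mechanism is Lemma \ref{collision}: when $p$ branch points collide, they leave behind a Hecke modification with a free parameter, over which we can average.

\section{Basic theory of the Cartier operator}\label{basic}

Until Section \ref{distribution} we work over an arbitrary algebraically closed field $k$ of characteristic $p$. Put $r=p-1$. Let $X$ and $X'$ be projective lines with coordinates $x$ and $t$, and let $F:X\to X'$ be given by $t=x^p$.

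Let $V$ be the space of polynomials in $x$ of degree at most $p-2$, viewed as binary forms. It is a representation of $\SL_2$ of dimension $r$, with an invariant non-degenerate alternating form. For $\sigma\in X$, let $V_\sigma^\kappa$ be the subspace of forms vanishing to order at least $\kappa$ at $\sigma$. It has codimension $\kappa$, and its orthogonal complement is $V_\sigma^{r-\kappa}$.

The map $v(t,x)\mapsto v(x^p,x)\,dx$ identifies $V\otimes k[t]$ with the module of exact polynomial differentials. Since $v(x^p,x)\equiv v(z^p,x)$ modulo $(x-z)^p$, we have for $\kappa\le r$
\begin{equation}\label{divisible}
(x-z)^\kappa\mid v(x^p,x)\iff v(z^p,x)\in V_z^\kappa .
\end{equation}

For $j\not\equiv0\pmod m$, set $\kappa(j)=\lfloor p\{j/m\}\rfloor=p\{j/m\}-\{pj/m\}$. As $p>m$,
\begin{equation}\label{kappa}
1\le\kappa(j)\le r-1,\qquad \kappa(-j)=r-\kappa(j),\qquad \kappa\text{ is injective on non-zero residues.}
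\end{equation}
Given a cover $C$ with branch points $z_i$ of colors $c_i$, let $\Lambda_j\subset V\otimes\OO_{X'}$ be the sheaf of sections whose value at $F(z_i)$ lies in $V_{z_i}^{\kappa(jc_i)}$ for all $i$. We define $E_j=\Lambda_j(e_j)$. Up to a twist, these are the eigenbundles of the direct image of Raynaud's sheaf of locally exact differentials \cite{Ray}.

\begin{lem}\label{cartier}
We have $\deg E_j=e_{pj}-e_j$ and $E_{m-j}\cong E_j^\vee$, and $E_{m/2}$ is symplectic. Formula \eqref{aformula} holds. In particular, $C$ is ordinary if and only if all the $E_j$ are trivial.
\end{lem}

\begin{proof}
The degree of $\Lambda_j$ is $-\sum_i\kappa(jc_i)=e_{pj}-pe_j$. By \eqref{kappa}, the form on $V$ gives a perfect pairing $\Lambda_j\times\Lambda_{m-j}\to\OO(-\sum F(z_i))$, and $e_j+e_{m-j}$ is the number of branch points. This proves the first sentence.

The construction is compatible with $\SL_2$, acting on $X'$ through Frobenius, so we may assume that $\infty$ is not a branch point. Put $y_j=y^j/\prod_cf_c^{\lfloor jc/m\rfloor}$. For $0<j<m$, the differentials $v\,dx/y_j^p$ with $v\in k(x)$ run through the non-trivial eigenspaces of the Galois group. Such a differential is regular if and only if $v$ is a polynomial of degree at most $pe_j-2$ divisible by $\prod_cf_c^{\kappa(jc)}$. The Cartier operator permutes the eigenspaces, and it kills $v\,dx/y_j^p$ if and only if $v\,dx$ is exact. For exact $v\,dx$, the degree bound says that the degree in $t$ is at most $e_j-1$. Hence \eqref{divisible} gives $a(C)=\sum_{j=1}^{m-1}h^0(E_j(-1))$. Finally, $h^0(E(-1))+h^0(E^\vee(-1))=\|E\|$.
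\end{proof}

\section{Hecke modifications}

\subsection{Modifications and level structures}

From now on $j$ runs over $1\le j\le m/2$. Let $\Gsc$ be the product over $j$ of $\SL(V)$ for $j<m/2$ and of $\Sp(V)$ for $j=m/2$, and let $G$ be its adjoint group. As $p\nmid 2r$, both have Lie algebra $\g=\bigoplus\g_j$, each $\g_j$ is simple, and the trace form is non-degenerate. We map $\SL_2$ diagonally to $\Gsc$, and write $\partial=d/dx\in\mathfrak{sl}_2\subset\g$.

Let $Q_s$ be the projective scheme that parametrizes an effective divisor $D$ of degree $s$ on $X'$ together with a tuple $\Lambda=(\Lambda_j)$ of sheaves
\[
V\otimes\OO(-D)\subset\Lambda_j\subset V\otimes\OO .
\]
If $m$ is even, we require that $\Lambda_{m/2}$ have colength $rs/2$ and that the alternating form on it take values in $\OO(-D)$. It is then perfect, by a comparison of degrees. We call $\Lambda$ a {\em modification along $D$}. Modifications along disjoint divisors can be intersected.

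For $\tau\in X'$, $\sigma\in X$ and a color $c$, let $\Lambda(\tau,\sigma,c)\in Q_1$ be the modification whose $j$-th member consists of the sections with value at $\tau$ in $V_\sigma^{\kappa(jc)}$. For a tuple $z$ of distinct points with colors $c_i$, put
\[
\Lambda(z)=\bigcap_i\Lambda(F(z_i),z_i,c_i).
\]
Tuples will always carry colors. These are arbitrary, and we omit them from the notation.

A {\em model} is a tuple $\V=(\V_j)$ of vector bundles on $X'$ extending $V\otimes\OO_{\A^1}$, such that the form on $\V_{m/2}$ is perfect with values in a line bundle. It defines a $G$-bundle. We fix a model $\V$. The letter $N$ will denote an effective divisor on $X'$ containing $\infty$. Let $\B_N$ be the smooth algebraic stack of $G$-bundles $E$ on $X'$ with a level structure $E|_N\cong\V|_N$. Its first-order deformations at $E$ are given by $H^1(\ad E(-N))$.

Suppose that $\Lambda$ is a modification along a divisor $D$ disjoint from $N$, and that $E\in\B_{N+D}$. Locally $E$ comes from a tuple of vector bundles, and their restrictions to $D$ are identified with $V\otimes\OO_D$ up to units. Taking the inverse images of the $\Lambda_j/V\otimes\OO(-D)$ defines a point $E\Lambda\in\B_N$.

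\begin{lem}\label{heckesmooth}
The morphism $\B_{N+D}\to\B_N$, $E\mapsto E\Lambda$, is smooth.
\end{lem}

\begin{proof}
Its differential is induced by the inclusion $\ad E(-N-D)\subset\ad(E\Lambda)(-N)$. The cokernel is torsion, so the map on $H^1$ is onto.
\end{proof}

Let $U_d(N)\subset X^d$ be the set of tuples of distinct points with $F(z_i)\notin N$, and put $U_d=U_d(\infty)$. We have a morphism
\[
\Phi:U_d(N)\to\B_N,\qquad z\mapsto\V\Lambda(z).
\]
Only modifications with $\tau=F(\sigma)$ occur in $\Lambda(z)$. The next lemma removes this constraint in the limit. Note that multiplying each $\Lambda_j$ by a rational function does not change the associated $G$-bundle.

\begin{lem}\label{collision}
Let $\tau\in X'$ and $\sigma\in X$, and let $c$ be a color. The modification along $p\tau$ whose $j$-th member is $\Lambda_j(\tau,\sigma,c)\otimes\OO(-\kappa(jc)\tau)$ lies in the closure in $Q_p$ of the set of $\Lambda(z)$, where $z$ consists of $p$ points of color $c$.
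\end{lem}

\begin{proof}
The closure is stable under $\SL_2$, and the orbit of $(\tau,\sigma)=(0,\infty)$ is dense in $X'\times X$. So it is enough to treat this pair. Let $z$ list the points $\epsilon a$ with $a\in\F_p$. They are the roots of $f=t-\epsilon^{p-1}x$. Write $\kappa=\kappa(jc)$. The differentials
\[
f^\kappa x^i\,dx\quad(0\le i\le p-2-\kappa),\qquad d(f^{\kappa+1}x^{i+1})\quad(0\le i\le p-2)
\]
are exact and divisible by $f^\kappa$. By \eqref{divisible}, they lie in $\Lambda_j(z)$ over $\A^1$ for $\epsilon\neq0$. Hence the flat limit at $\epsilon=0$ contains $t^\kappa V_\infty^\kappa+t^{\kappa+1}V[t]$. This module has colength $\kappa r+\kappa=\kappa p$, which is the colength of $\Lambda_j(z)$. It is therefore equal to the limit.
\end{proof}

\subsection{The smooth locus of $\Phi$}

In this subsection we show that $\Phi$ is smooth outside a set of large codimension. We begin with some linear algebra. Fix a color $c$ and write $\kappa_j=\kappa(jc)$. Let $\pp_\sigma\subset\g$ be the stabilizer of $(V_\sigma^{\kappa_j})_j$, let $\uu_\sigma$ be its nilradical, and let $\uu'_\sigma\subset\uu_\sigma$ be the subspace orthogonal to $\mathfrak{sl}_2$. For $\sigma\neq\infty$ we have $\mathfrak{sl}_2\subset k\partial+\pp_\sigma$, so $\uu'_\sigma$ is the subspace orthogonal to $\partial$.

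\begin{lem}\label{negative}
For every non-zero subspace $W\subset\g$ and all but finitely many $\sigma$,
\[
\dim(W\cap\uu'_\sigma)+\dim(W\cap\pp_\sigma)-\dim W<0 .
\]
\end{lem}

\begin{proof}
Let $\mu(W)$ be the value of the left side for general $\sigma$. We have $\mu(W_1+W_2)+\mu(W_1\cap W_2)\ge\mu(W_1)+\mu(W_2)$. So there is a largest subspace $W$ maximizing $\mu$. It is stable under $\SL_2$ and satisfies $\mu(W)\ge\mu(0)=0$. We have to show that $W=0$.

Let $\iota(\theta)=-\theta^*$, where the adjoint is taken with respect to the form on $V$. We claim that $\iota W=W$. Identify $\mathrm{End}(V)$ with $V\otimes V$, that is, with forms of bidegree $(p-2,p-2)$. Then $\iota$ exchanges the two variables. Filter by the order of vanishing along the diagonal. The graded pieces are the spaces of binary forms of degree $2i$, for $0\le i\le p-2$. On such a piece, $\iota$ acts by $(-1)^{i+1}$ and the suitably normalized Casimir operator acts by $i(i+1)$. If $i(i+1)\equiv i'(i'+1)\pmod p$, then $i'=i$ or $i'=p-1-i$, so $i$ and $i'$ have the same parity. Thus $\iota$ is a polynomial in the Casimir operator. The same polynomial works on each $\g_j$, and the claim follows.

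Take $\sigma=0$ and write $\g=\uu^-\oplus\mathfrak l\oplus\uu$ for the grading defined by $V=V_0^{\kappa_j}\oplus V_\infty^{r-\kappa_j}$. Here $\uu=\uu_0$ and $\mathfrak l\oplus\uu=\pp_0$. The composite of $\iota$ with an element of $\SL_2$ exchanging $0$ and $\infty$ preserves $W$ and $\mathfrak l$, and exchanges $\uu$ and $\uu^-$. Therefore
\[
\dim(W\cap\uu'_0)\le\dim(W\cap\uu)=\dim(W\cap\uu^-)\le\dim W-\dim(W\cap\pp_0).
\]
Since $\mu(W)\ge0$, equality holds throughout. Hence $W\cap\uu\subset\uu_0'$, and $W$ is stable under the projection onto $\uu^-$. By symmetry it is stable under the projection onto $\uu$, so it is graded. The normalizer $\mathfrak n$ of $W$ in $\g$ is then a graded subalgebra containing $\mathfrak{sl}_2$.

We show that $\mathfrak n=\g$. The algebra $\mathfrak{sl}_2$ contains $\mathsf e=\partial$ and $\mathsf f=x^2\partial+2x$. On $V$ these are $\sum_{i=1}^{r-1}\mathsf e_i$ and $\sum_{i=1}^{r-1}\mathsf f_i$, for the root vectors $\mathsf e_i:x^i\mapsto ix^{i-1}$ and $\mathsf f_i:x^{i-1}\mapsto(i+1)x^i$. We have $[[\mathsf e_i,\mathsf f_i],\mathsf e_i]=2i(i+1)\mathsf e_i$, and likewise for $\mathsf f_i$ with the opposite sign. As $\mathfrak n$ is graded, it contains the tuples $(\mathsf e_{\kappa_j})_j$ and $(\mathsf f_{\kappa_j})_j$. By \eqref{kappa}, the numbers $\kappa_j(\kappa_j+1)$ are distinct modulo $p$. Decomposing the two tuples under their bracket, we find that $\mathfrak n\cap\g_j$ contains $\mathsf e_{\kappa_j}$ and $\mathsf f_{\kappa_j}$ for each $j$.

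Suppose that $\mathfrak n\cap\g_j$ contains the positive and negative root vectors at a node of the Dynkin diagram. Bracket the coroot with $\mathsf e$ and with $\mathsf f$. This shows that $\mathfrak n\cap\g_j$ contains a combination, with non-zero coefficients, of the positive root vectors at the adjacent nodes, and also one of the negative root vectors. If only one adjacent node is new, we obtain its root vectors. Two new nodes can occur only at the first step and only for $j<m/2$. In that case $\kappa_j\ne r/2$, so $i(i+1)$ takes different values at $i=\kappa_j\pm1$, and the bracket of the two combinations separates the two nodes as before. We obtain all the simple root vectors, and so $\mathfrak n=\g$.

Thus $W$ is an ideal. If it contained $\g_j$, it would contain the element $\mathsf f_{\kappa_j}$ of $\uu$, which is not orthogonal to $\partial$. Hence $W=0$.
\end{proof}

Let $\Lambda$ be a modification along $D\subset\A^1$. View $\ad(\V\Lambda)$ as a subsheaf of $\g\otimes k(t)$, and let $\W(\Lambda)$ be the subsheaf of those $\theta$ for which $\tr(\theta\partial)$ has no pole on $D$. Let $\alpha(\Lambda)$ be the largest degree of a line subbundle of $\W(\Lambda)$. Since $\W(\Lambda)$ is the kernel of a map $\ad(\V\Lambda)\to\OO(D)|_D$ between flat families, $\alpha$ is upper semicontinuous. We say that $z\in U_d$ is {\em $M$-good} if $\alpha(\Lambda(z))<-M$. This is an open condition.

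\begin{lem}\label{goodsmooth}
If $z\in U_d(N)$ is $M$-good and $\deg N\le M$, then $\Phi$ is smooth at $z$.
\end{lem}

\begin{proof}
Replace $z_i$ by $z_i+\epsilon$, with $\epsilon^2=0$. The point $F(z_i)$ does not move, and the subspaces $V_{z_i}^\kappa$ are multiplied by $1-\epsilon\partial$. By Serre duality, the resulting class in $H^1(\ad(\V\Lambda(z))(-N))$ is, up to sign, the functional
\[
\theta\mapsto\operatorname{Res}_{F(z_i)}\tr(\theta\partial)\qquad\text{on } H^0(\ad(\V\Lambda(z))\otimes\Omega^1(N)).
\]
The poles at the $F(z_i)$ are simple. So a section killed by all these functionals lies in $H^0(\W(\Lambda(z))\otimes\Omega^1(N))$, which is zero.
\end{proof}

\begin{prop}\label{codim}
Let $c_1=3p^4+1$. There is $n_0=n_0(\V)\geq1$ such that, for $M\ge n_0$ and $d\ge c_1M$, the tuples that are not $M$-good have codimension at least $M$ in $U_d$.
\end{prop}

\begin{proof}
Put $R=\dim\g\le p^3$. We first study free modifications, using a height function of the kind introduced by Eskin, Margulis and Mozes \cite{EMM}. For $\W=\bigoplus_{i=1}^R\OO(a_i)$ with $a_1\ge\dots\ge a_R$, set
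\[
\mu_i=\frac{a_1+\dots+a_i}{i},\qquad \phi(\W)=\max_i(\mu_i+A_i),\qquad\text{where } A_1=0,\ A_{i+1}=2A_i+10 .
\]
Take $\W=\W(\Lambda)$, a point $\tau\in\A^1$ outside $D$, and a color $c$. For $\sigma\neq\infty$ put $\W_\sigma=\W(\Lambda\cap\Lambda(\tau,\sigma,c))$. We claim that
\begin{equation}\label{drift}
\phi(\W_\sigma)\le\phi(\W)-1/R\qquad\text{for general }\sigma .
\end{equation}

Near $\tau$, we have $\W=\g\otimes\OO$, while $\W_\sigma$ is generated by $(t-\tau)^{-1}\uu'_\sigma+\pp_\sigma+(t-\tau)\g$. Thus $\W(-\tau)\subset\W_\sigma\subset\W(\tau)$, and each $a_i$ changes by at most $1$. It therefore suffices to show that $a_1+\dots+a_i$ decreases for each $i$ with $\mu_i+A_i>\phi(\W)-2$.

Let $i$ be such an index, and let $\W'$ be the sum of the first $i$ summands of $\W$. If $i<R$, then $a_1<\mu_i+A_i+2$ and $\mu_{i+1}<\mu_i-A_i-8$. These give
\[
a_i\ge\mu_i-i(A_i+2),\qquad a_{i+1}<\mu_i-(i+1)(A_i+8),
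\]
so that $a_i-a_{i+1}\geq8$. Consequently the first $i$ summands of $\W_\sigma$ have the same generic fiber as $\W'$. This is also true for $i=R$. Let $W\subset\g$ be the fiber of $\W'$ at $\tau$. Passing from $\W$ to $\W\cap\W_\sigma$ lowers the degree of the subbundle with this generic fiber by $\dim W-\dim(W\cap\pp_\sigma)$. Passing on to $\W_\sigma$ raises it by at most $\dim(W\cap\uu'_\sigma)$, as one sees by taking residues. Now \eqref{drift} follows from Lemma \ref{negative}.

Iterating \eqref{drift}, we find, for any $s$ colors, an intersection of $s$ modifications $\Lambda(\tau_i,\sigma_i,c_i)$ with $\alpha\le O_\V(1)-s/R$. By Lemma \ref{collision} and semicontinuity, the same bound holds for $\Lambda(z)$ when $z$ is a general tuple made of $s$ groups of $p$ points of equal color. Adding one point to a tuple increases $\alpha$ by at most $1$, and all but fewer than $pm$ points of any tuple can be arranged in such groups. So there is $\alpha_0=\alpha_0(\V)$ such that $\alpha(\Lambda(z))\le\alpha_0-d/(pR)$ for general $z\in U_d$.

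Finally, let $z$ be the generic point of a subvariety of codimension less than $M$. Some $d-M$ of its coordinates are algebraically independent. Hence
\[
\alpha(\Lambda(z))\le\alpha_0-\frac{d-M}{pR}+M\le\alpha_0-2M,
\]
and $z$ is $M$-good as soon as $M>\alpha_0$.
\end{proof}

\section{Set-up for the cohomological argument}

We use bounded constructible complexes of $\overline{\mathbb Q}_\ell$-sheaves, with $\ell\neq p$. For perverse sheaves on stacks, see \cite{LO}. On a smooth variety or stack, we write $\K\in P^{\le b}$ if the support of $\mathcal H^i(\K)$ has codimension at least $i-b$ for all $i$. This is the perverse $t$-structure, shifted so that lisse sheaves lie in degree $0$. We will use the following properties.

\begin{itemize}
\item[(a)] Smooth pullback is $t$-exact. Extension by zero from an open subset preserves $P^{\le b}$. Restriction to a smooth closed substack of codimension $h$ sends $P^{\le b}$ to $P^{\le b+h}$.
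\item[(b)] Let $\K\in P^{\le b}$ on a smooth variety of dimension $d$, and let $Z$ be locally closed of codimension at least $L\ge0$. Then $H^i_c(Z,\K)=0$ for $i>2d+b-L$. Indeed, $\mathcal H^a(\K)$ contributes only in degrees at most $a+2d-2\max(L,a-b)$.
\item[(c)] The nearby cycle functor $\Psi$ is right $t$-exact. It commutes with smooth pullback, with proper pushforward, and with the external product by a complex on a fixed $k$-variety \cite[4.4.2]{BBD}, \cite[\S4]{Ill}. For stacks we apply this on smooth charts.
\item[(d)] Let $\pi$ be smooth and surjective, with connected fibers of dimension $h$. Then $\pi^*$ is fully faithful on perverse sheaves, and its image is closed under subquotients. The functor $R\pi_!$ sends $P^{\le b}$ to $P^{\le b+2h}$. For perverse $\mathcal P$, the sheaf $\pi^*\,{}^pH^{2h}R\pi_!\mathcal P$ is a quotient of $\mathcal P$ \cite[4.2.4--4.2.6]{BBD}. We ignore Tate twists.
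\end{itemize}

Fix a trivialization of the $G$-bundle $\V$ on the formal disc at $\infty$, a root subgroup $u_0:\mathbb G_a\to G$, and an element $\lambda\in k[[1/t]]$. The group $\mathbb G_a$ acts on $\B_N$ by changing the level structure at $\infty$ by $u_0(\xi\lambda)$, for $\xi\in\mathbb G_a$. Write $\mathrm{act}:\mathbb G_a\times\B_N\to\B_N$ for this action. It commutes with all modifications supported in $\A^1$. Fix also a non-constant Artin--Schreier sheaf $\mathcal L_\psi$ on $\mathbb G_a$.

\begin{defn}
A complex $\K$ on $\B_N$ is {\em admissible of type $(b,n)$} if $n\ge\max(n_0,\deg N)$ and
\[
\K\in P^{\le b},\qquad \mathcal H^i(\K)=0\ \text{ for } i>b+n,\qquad \mathrm{act}^*\K\cong\mathcal L_\psi\boxtimes\K .
\]
\end{defn}

Let $\Lambda$ be a modification along a divisor $D$ disjoint from $N$. We write $\K_\Lambda$ for the pullback of $\K$ under $E\mapsto E\Lambda$. By Lemma \ref{heckesmooth}, it is admissible of type $(b,n+\deg D)$ on $\B_{N+D}$.

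\begin{lem}\label{pullback}
If $\K$ is admissible of type $(b,n)$ and $d\ge c_1n$, then $\Phi^*\K\in P^{\le b}$ on $U_d(N)$.
\end{lem}

\begin{proof}
This holds on the $n$-good locus by Lemma \ref{goodsmooth}. The complement has codimension at least $n$ by Proposition \ref{codim}, and $\mathcal H^i(\K)=0$ for $i-b>n$.
\end{proof}

Averaging over a projective line can raise $b$ by $2$. For admissible complexes it raises $b$ by at most $1$.

\begin{prop}\label{average}
Let $\K$ be admissible of type $(b,n)$ on $\B_N$. Fix $\tau\notin N$ and a color $c$, and consider
\[
\B_{N+\tau}\xleftarrow{\ \pi\ }\B_{N+\tau}\times X\xrightarrow{\ \beta\ }\B_N,\qquad \beta(E,\sigma)=E\Lambda(\tau,\sigma,c).
\]
Then $R\pi_*\beta^*\K$ is admissible of type $(b+1,n+1)$.
\end{prop}

\begin{proof}
The equivariance and the bound on cohomology sheaves follow from proper base change. By (d), it remains to show that $\mathcal Q={}^pH^2R\pi_*\beta^*\mathcal P$ is zero, where $\mathcal P={}^pH^b\K$.

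Let $P\subset G$ be the parabolic subgroup with Lie algebra $\pp_0$. The map $\beta$ is smooth and surjective. Its fibers are connected, since a point of a fiber consists of an inverse modification, which varies in a flag variety, a point $\sigma$, and a level structure at $\tau$, which then varies in a coset of $P$. By (d), there is a quotient $\mathcal P'$ of $\mathcal P$ with $\pi^*\mathcal Q\cong\beta^*\mathcal P'$. We will show that $\mathcal P'$ is lisse, and then that it is zero.

Both steps use the following form of strong approximation. Let $A$ be the coordinate ring of $X'\setminus\tau$. Every $G$-bundle on $X'\setminus\tau$ is trivial. The map $\Gsc(A)\to G(\OO_N)$ is onto, because $\Gsc(\OO_N)$ is generated by root elements and $\Gsc\to G$ is \'etale. Hence every $E\in\B_N(k)$ has a trivialization away from $\tau$ compatible with its level structure, relative to a fixed trivialization of $\V|_N$. Let $K_\tau$ be the completion of $k(t)$ at $\tau$. It follows that two points in the same connected component of $\B_N$ are obtained from one another by regluing at $\tau$ with an element of $G(K_\tau)$. This element comes from $\Gsc(K_\tau)$, since the cokernel of $\Gsc(K_\tau)\to G(K_\tau)$ is detected by the degrees of the bundles.

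Let $Z\subset\B_N$ be the complement of the largest open substack on which $\mathcal P'$ is lisse. It is nowhere dense, and $\beta^{-1}Z$ is a union of fibers of $\pi$. Fix $E\in\B_{N+\tau}(k)$, and consider the set of $g\in G$ such that the modification of $E$ at $\tau$ along $g(V_0^{\kappa(jc)})_j$ lies in $Z$. It is stable under right multiplication by $P$ and by the image of $\SL_2$. These generate $G$, because $P$ is a maximal parabolic subgroup in each factor and contains the image of $\SL_2$ in none. So either all or none of these modifications of $E$ lie in $Z$.

Now suppose that $E'=\beta(E,0)$ lies in $Z$. By what we have just shown, the set of $g\in\Gsc(K_\tau)$ that reglue $E'$ to a point of $Z$ is stable under right multiplication by the stabilizers of the lattices of $E'$ and of $E$. In each factor these are distinct maximal parahoric subgroups containing a common Iwahori subgroup. They therefore generate $\Gsc(K_\tau)$. Then $Z$ contains a connected component of $\B_N$, which is absurd. Hence $Z$ is empty and $\mathcal P'$ is lisse.

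Suppose that $\mathcal P'\neq0$. On a dense open substack, $\mathcal P'$ is a quotient of $\mathcal H^b(\K)$. Choose a point $E$ there with $\mathcal P'_E\ne0$, and let $o:\mathbb G_a\to\B_N$ be its orbit map. Choose $\tilde\lambda\in A$ whose image in $\OO_N$ is $\lambda$ at $\infty$ and $0$ elsewhere. In a trivialization as above, $o(\xi)$ is obtained by regluing $E$ at $\tau$ with $u_0(\pm\xi\tilde\lambda)$. So $o$ factors through the affine Grassmannian at $\tau$, which is ind-projective, and hence $o$ extends to $\PP^1$. Therefore $o^*\mathcal P'$ is constant. But $o^*\mathcal H^b(\K)$ is a sum of copies of $\mathcal L_\psi$, and has no non-zero constant quotient on a dense open subset of $\mathbb G_a$. This contradiction shows that $\mathcal P'=0$, and so $\mathcal Q=0$.
\end{proof}

\section{Vanishing of cohomology}

Our goal in this section is the following result. Put $c_2=2c_1+2$.

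\begin{thm}\label{vanishing}
Let $\K$ be admissible of type $(b,n)$ on $\B_N$, let $\gamma\ge0$ be an integer, and suppose that $d\ge c_2(n+(p+2)\gamma)$. Then
\[
H^i_c(U_d(N),\Phi^*\K)=0\qquad\text{for } i>2d+b-\gamma .
\]
\end{thm}

For $\gamma=0$ this follows from Lemma \ref{pullback} and (b). For the rest of the section we assume the theorem for all values up to $\gamma$. We fix $\K$ of type $(b,n)$ and $d\ge c_2(n+(p+2)(\gamma+1))$. Since $d\geq pm$, we can set aside $p$ of the $d$ points that have a common color $c$. Put
\[
d'=d-p,\qquad i_0=2d'+b-\gamma,\qquad L=\gamma+2,\qquad M=n+p+2L .
\]
The hypothesis on $d$ gives
\begin{equation}\label{budget}
\begin{gathered}
d'\ge c_2(n+p+(p+2)\gamma),\qquad d'-2L\ge c_1M,\\
d'-h\ge c_2\bigl(n+p+h+(p+2)(\gamma+1-h)\bigr)\quad\text{for }1\le h\le\gamma+1 .
\end{gathered}
\end{equation}

For $s\le p$, let $Q_s(N)\subset Q_s$ be the open set where $D$ is disjoint from $N$. Pushforward with compact supports gives constructible sheaves $\mathcal R^i$ on $Q_s(N)$ with stalks
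\[
\mathcal R^i_\Lambda=H^i_c(U_{d'}(N+D),\Phi^*\K_\Lambda).
\]
By the induction hypothesis, $\mathcal R^i=0$ for $i>i_0$. We write $\mathcal R=\mathcal R^{i_0}$.

\subsection{Specialization}

\begin{lem}\label{specialization}
Let $Y\to Q_s(N)$ be a morphism from a smooth connected curve with geometric generic point $\bar\eta$, and let $y_0\in Y(k)$. There is a surjection $\mathcal R_{y_0}\to\mathcal R_{\bar\eta}$, and the inertia group at $y_0$ acts trivially on $\mathcal R_{\bar\eta}$.
\end{lem}

\begin{proof}
Write $(D_y,\Lambda_y)$ for the image of $y$. On the open subset of $X^{d'}\times Y$ where $z\in U_{d'}(N+D_y)$, take the pullback of $\K$ under $(z,y)\mapsto\V(\Lambda(z)\cap\Lambda_y)$. Let $\mathcal G$ be its extension by zero, and let $\Psi$ denote nearby cycles at $y_0$. Then
\[
\mathcal R_{\bar\eta}=H^{i_0}(X^{d'},\Psi\mathcal G),\qquad \Psi\mathcal G\in P^{\le b},
\]
by properness, Lemma \ref{pullback} and (c).

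{\em An exceptional set.} For $z\in X^{d'}$, partition the indices into three sets. Let $J$ consist of those $i$ with $F(z_i)\in D_{y_0}$. Let $J'$ consist of the remaining $i$ for which $F(z_i)\in N$ or $z_i$ equals another coordinate. Let $J''$ be the rest. Let $Z$ be the closure of the set of $z$ such that $|J|\ge L$, or $|J|+|J'|\ge2L$, or $z_{J''}$ is not $M$-good. Each of the first two conditions has codimension at least $L$. When they fail, so does the third, by Proposition \ref{codim} and \eqref{budget}. Thus $Z$ has codimension at least $L$, and (b) gives $H^i(Z,\Psi\mathcal G)=0$ for $i\ge i_0$.

{\em The local structure.} Let $z^0\notin Z$, with partition $J,J',J''$, and put $h=|J|$. Let $W^\circ\subset X^J\times Y$ be the open set where $z_J\in U_h(N+D_y)$. Let $W$ be the closure in $X^J\times Y\times Q_{s+h}$ of the graph of $\Lambda(z_J)\cap\Lambda_y$ over $W^\circ$. It is proper over $X^J\times Y$, and the projection is an isomorphism over $W^\circ$. A point $w\in W$ carries a modification $\Lambda_w$ along $D_w=D_y+\sum_{i\in J}F(z_i)$.

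Let $\B'\to X^{J'}$ be the smooth stack whose fiber over $z_{J'}$ is $\B_{N'}$, with $N'=N+\sum_{i\in J'}F(z_i)$. Over $U_{|J'|}(N)$, pull back $\K$ under $E\mapsto E\Lambda(z_{J'})$, and let $\K'$ be the extension by zero to $\B'$. Neither $\B'$ nor $\K'$ depends on $y$.

Let $\Omega\subset X^{d'}\times Y$ be the open set where $N'$, $D_w$ and the points $F(z_i)$ for $i\in J''$ are pairwise disjoint, and $z_{J''}$ is $M$-good. It contains $(z^0,y_0)$. Let $\varpi:\tilde\Omega\to\Omega$ be the base change of $W\to X^J\times Y$, and define
\[
\beta:\tilde\Omega\to\B'\times W,\qquad (z,w)\mapsto\bigl((\V\Lambda(z_{J''}))\Lambda_w,\ w\bigr).
\]
Both sides are smooth over $X^{J'}\times W$. On each fiber, $\beta$ is the composite of $\Phi$, with values in $\B_{N'+D_w}$, and of $E\mapsto E\Lambda_w$. As $\deg(N'+D_w)\le M$, Lemmas \ref{goodsmooth} and \ref{heckesmooth} show that $\beta$ is smooth. Let $1_{W^\circ}$ be the constant sheaf on $W^\circ$, extended by zero. Then $\mathcal G|_\Omega=R\varpi_*\beta^*(\K'\boxtimes1_{W^\circ})$. By (c), on the fiber of $\Omega$ over $y_0$ we have
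\begin{equation}\label{local}
\Psi\mathcal G=R\varpi_*\beta^*(\K'\boxtimes\Psi1_{W^\circ}).
\end{equation}

If $J'\ne\emptyset$, then $\K'$ is zero over $z^0_{J'}$. So $\Psi\mathcal G$ is zero at $z^0$.

Suppose now that $J'=\emptyset$, so that $\K'=\K$. Then $z^0$ lies in the stratum
\[
S=\{z_J^0\}\times U_{d'-h}(N_S),\qquad N_S=N+D_{y_0}+\sum_{i\in J}F(z_i^0).
\]
There are finitely many such strata. Let $W_0$ be the fiber of $W$ over $(z^0_J,y_0)$, and let $\beta_0:\B_{N_S}\times W_0\to\B_N$ send $(E,w)$ to $E\Lambda_w$. By \eqref{local} and proper base change,
\[
\Psi\mathcal G|_{S\setminus Z}=\Phi^*\K_S,\qquad\text{where }\ \K_S=R\pr_{1*}\bigl(\beta_0^*\K\otimes\pr_2^*(\Psi1_{W^\circ}|_{W_0})\bigr).
\]

We claim that $\K_S$ is admissible of type $(b+h,n+p+h)$. The equivariance is inherited from $\K$. By (c), the support of $\mathcal H^a(\Psi1_{W^\circ})$ has dimension at most $h-a$, so $\mathcal H^i(\K_S)=0$ for $i>b+n+2h$. For the remaining condition, let $\B''$ be the smooth stack with fibers $\B_{N+D_w}$ over the open subset of $X^J\times Y$ where $D_w$ is disjoint from $N$. Over $W^\circ$, pull back $\K$ under $E\mapsto E\Lambda_w$, and let $\mathcal G''$ be the extension by zero. Lemma \ref{heckesmooth}, (a) and (c) give $\Psi\mathcal G''\in P^{\le b}$. The argument for \eqref{local}, with $\B''$ in place of $\Omega$, identifies $\K_S$ with the restriction of $\Psi\mathcal G''$ to the substack $z_J=z_J^0$. This substack has codimension $h$, so $\K_S\in P^{\le b+h}$. The claim is proved.

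{\em Conclusion.} Let $1\le h\le\gamma+1$. By \eqref{budget}, we may apply the induction hypothesis to $\K_S$ with $\gamma+1-h$ in place of $\gamma$. It gives $H^i_c(S,\Phi^*\K_S)=0$ for
\[
i>2(d'-h)+(b+h)-(\gamma+1-h)=i_0-1 .
\]
The set $S\cap Z$ has codimension at least $L-h$ in $S$. So Lemma \ref{pullback} and (b) give $H^i_c(S\cap Z,\Phi^*\K_S)=0$ for $i>2d'+b-L=i_0-2$. Hence $H^i_c(S\setminus Z,\Psi\mathcal G)=0$ for $i\ge i_0$.

For $h=0$ we get the open stratum $S_0=U_{d'}(N+D_{y_0})$. Here $W=Y$, and \eqref{local} identifies $\Psi\mathcal G$ on $S_0\setminus Z$ with $\Phi^*\K_{\Lambda_{y_0}}$, with trivial action of inertia. The same estimate on $S_0\cap Z$ shows that $H^{i_0}_c(S_0\setminus Z,\Psi\mathcal G)=\mathcal R_{y_0}$. The complement of $S_0\setminus Z$ is partitioned into pieces on which $\Psi\mathcal G$ has no compactly supported cohomology in degrees $\ge i_0$. Therefore the equivariant map $H^{i_0}_c(S_0\setminus Z,\Psi\mathcal G)\to H^{i_0}(X^{d'},\Psi\mathcal G)$ is onto.
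\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Choose $\tau\notin N$, and apply Lemma \ref{specialization} to the map $X\to Q_1(N)$ given by $\sigma\mapsto\Lambda(\tau,\sigma,c)$. The Galois representation $\mathcal R_{\bar\eta}$ is unramified everywhere on $X=\PP^1$, so it is trivial. Since $\mathcal R^i=0$ for $i>i_0$, the Leray spectral sequence and proper base change give
\[
\mathcal R_{\bar\eta}\cong H^2(X,\mathcal R)\cong H_c^{i_0+2}\bigl(U_{d'}(N+\tau),\Phi^*R\pi_*\beta^*\K\bigr),
\]
with $\pi$ and $\beta$ as in Proposition \ref{average}. By that proposition and the induction hypothesis, the cohomology on the right vanishes above degree $2d'+(b+1)-\gamma=i_0+1$. Hence $\mathcal R$ is zero at $\Lambda(\tau,\sigma,c)$ for general $\sigma$.

For such a $\sigma$, let $\Lambda^0\in Q_p(N)$ be the modification of Lemma \ref{collision}. It has the same effect on $G$-bundles as $\Lambda(\tau,\sigma,c)$, so $\mathcal R_{\Lambda^0}=0$. Suppose that $\mathcal R_{\Lambda(z)}\neq0$ for all $z$ in a dense open subset of $U_p(N)$. The image of this subset in $Q_p(N)$ is constructible and has $\Lambda^0$ in its closure. So there is a smooth curve $Y\to Q_p(N)$ through $\Lambda^0$ whose generic point maps into this image. This contradicts Lemma \ref{specialization}.

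Thus $\mathcal R$ is generically zero on $U_p(N)$, and $H_c^{2p}(U_p(N),\mathcal R)=0$. Consider the Leray spectral sequence for the projection $U_d(N)\to U_p(N)$ onto the $p$ points that were set aside. It gives $H^i_c(U_d(N),\Phi^*\K)=0$ for $i\ge2p+i_0=2d+b-\gamma$. This is the assertion for $\gamma+1$.
\end{proof}

\section{The distribution of $a$-numbers}\label{distribution}

We now return to $\F_q$. Put $K_\infty=\F_q((1/t))$. A model defined over $\F_q$ is the same as a tuple of lattices in $V\otimes K_\infty$, self-dual up to a scalar for $j=m/2$, and $\Gsc(K_\infty)$ acts on such models. For a member $f=(f_c)$ of $\FF$, write $\V_f$ for the tuple of vector bundles $\V\Lambda(z)$, where $z$ lists the roots of the $f_c$. Let $\mu_\V$ be the law of its isomorphism class.

A prime $P$ divides two given $f_c$, or divides one of them twice, with probability at most $|P|^{-2}$. Hence $|\FF|\ge q^d(1-2m^2/q)\geq q^d/2$ for $q\geq4p^2$.

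\begin{prop}\label{invariance}
There are constants $q_0$ and $\delta_1>0$, depending only on $p$, such that for $q\ge q_0$, every model $\V$ over $\F_q$ and every $g\in\Gsc(K_\infty)$,
\[
\|\mu_{g\V}-\mu_\V\|_1\ll_{q,\V,g}q^{-\delta_1d}.
\]
\end{prop}

\begin{proof}
Root elements generate $\Gsc(K_\infty)$. So we may assume that $g=u(1)$, where $u(\xi)=u_0(\xi\lambda)$ for a root subgroup $u_0$ and some $\lambda\in K_\infty$. Fix a tuple $\mathbf E$ of vector bundles that occurs as $(u(\xi)\V)_f$. Its line summands have degrees $O(d)$, so there are $d^{O(1)}$ choices for $\mathbf E$. Let $T$ be the reduced variety of pairs $(f,\xi)$ with $(u(\xi)\V)_f\cong\mathbf E$. By Fourier inversion in $\xi\in\F_q$, it suffices to prove that
\begin{equation}\label{sum}
\sum_{(f,\xi)\in T(\F_q)}\psi(\xi)\ll q^{d-2\delta_1d}
\end{equation}
for each non-trivial additive character $\psi$ of $\F_q$, uniformly in $\mathbf E$.

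Choose a model $\V^0$ that is preserved by all the $u(\xi)$. A suitable translate of the standard model by the maximal torus will do. We use $\V^0$ to define $\B_N$, $\Phi$ and the action of $\mathbb G_a$. Take $N$ to be a multiple of $\infty$ such that, after twisting, $\V^0_j(-N)\subset\V_j\subset\V_j^0$ for all $j$. We can then modify any $E\in\B_N$ at $\infty$ according to $u(\xi)\V$. Let $\mathcal T\subset\mathbb G_a\times\B_N$ be the locally closed substack where the result is the $G$-bundle defined by $\mathbf E$. Let $\K$ be the pushforward with compact supports of $\mathcal L_{\psi}(\xi)$ from $\mathcal T$ to $\B_N$.

The complex $\K$ lies in degrees at most $2$. Translation in $\xi$ shows that it is equivariant with respect to $\mathcal L_\psi^{\pm1}$. So it is admissible of type $(2,n)$, with $n$ independent of $\mathbf d$ and $\mathbf E$. The cohomology of $T$ is a direct summand of that of the finite \'etale cover obtained by ordering the roots. Theorem \ref{vanishing} therefore gives
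\begin{equation}\label{range}
H^i_c(T_{\overline\F_q},\mathcal L_\psi)=0\qquad\text{for } i>2d-d/c_3+O(1),\quad\text{where } c_3=(p+2)c_2 .
\end{equation}

To bound Betti numbers, let $\tilde T\to T$ be the torsor of isomorphisms $\mathbf E\to(u(\xi)\V)_f$ of tuples of vector bundles. Its structure group $H$ is a product of groups of the form $\Aut(E_j)$. It is connected, and $|H(\F_q)|\gg q^{\dim H}$. By Lang's theorem, the sum of $\psi(\xi)$ over $\tilde T(\F_q)$ is $|H(\F_q)|$ times the sum in \eqref{sum}. The compactly supported cohomology sheaves of $\tilde T\to T$ are geometrically constant, since $H$ is connected. So \eqref{range} holds for $\tilde T$, with the bound increased by $2\dim H$.

Up to nilpotents, $\tilde T$ is cut out in an affine space by the following conditions.
\begin{itemize}
\item The product $f_*=\prod f_c$ is square-free. That is, $Af_*+Bf_*'=1$ for polynomials with $\deg A\le d-2$ and $\deg B\le d-1$, which are then unique.
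\item The images of the standard basis of $\mathbf E$ over $\A^1$ are exact differentials $v\,dx$, with $v=w\prod_cf_c^{\kappa(jc)}$ for polynomials $w$.
\item The resulting maps are regular at $\infty$. These equations have degree $2$, because $u(\xi)$ acts on $V$ by a matrix of degree $1$ in $\xi$.
\item Their determinants at $\infty$ are invertible. As the degrees of the bundles agree, the maps are then isomorphisms.
\end{itemize}
In the coefficients of these polynomials, $\xi$, and the inverses of the determinants, this is a system of equations of degree at most $p^2$. The numbers of variables and of equations are $O_p(d)+O_{\V,g}(1)$. One more equation, of degree $p$, gives an Artin--Schreier cover whose cohomology contains $H_c^*(\tilde T_{\overline\F_q},\mathcal L_\psi)$.

Katz \cite[Theorem 12]{Katz} shows that a subscheme of $\A^{n_1}$ defined by $n_2$ equations of degree at most $n_3$ has total compactly supported Betti number at most $3(n_3+2)^{n_1+n_2}$. In our case this is $O(c_4^d)$, with $c_4$ depending only on $p$. By the trace formula and Deligne's bound on weights \cite{Del}, the sum in \eqref{sum} is
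\[
\ll c_4^d\,q^{d-d/(2c_3)} .
\]
We may take $q_0=\max(4p^2,c_4^{4c_3})$ and $\delta_1=1/(8c_3)$.
\end{proof}

It remains to show that a measure which is almost invariant in this sense is close to $\nu=\prod_j\nu_j$.

\begin{proof}[Proof of Theorem \ref{main}]
If $\infty$ is not a branch point, let $\V$ be the standard model. If it is a branch point of color $c$, let $\V=\Lambda(\infty,\infty,c)$. Twisting the $j$-th member by $\OO(e_j)$ identifies $\mu=\mu_\V$ with the law of $(E_j)$.

For a tuple of lattices $\mathbf L$, let $\Sigma(\mathbf L)$ be the finite set of $\mathbf L'\in\Gsc(K_\infty)\mathbf L$ with $t^{-1}L_j\subset L_j'\subset tL_j$ for all $j$. Replacing the lattices at $\infty$ by a uniformly random element of $\Sigma$ defines a Markov operator $\mathsf T$ on isomorphism classes of tuples of bundles of the given degrees. The measure $\mu\mathsf T$ is the average of the $\mu_{\V'}$ over $\V'\in\Sigma(\V)$. So Proposition \ref{invariance} gives
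\[
\|\mu\mathsf T-\mu\|_1\ll q^{-\delta_1d}.
\]

The state space of $\mathsf T$ is $\Gsc(\F_q[t])\backslash\Gsc(K_\infty)/K$, where $K$ is the stabilizer of a tuple of lattices, and Haar measure induces $\nu$ on it. Moreover $\mathsf T$ is a tensor product of self-adjoint Hecke operators $\mathsf T_j$. The support of $\mathsf T_j$ contains the identity and generates the $j$-th factor, since it strictly contains a maximal parahoric subgroup. By a theorem of Bekka and Lubotzky \cite[Theorem 1]{BL}, the action of a simple algebraic group over a local field on its quotient by a lattice has a spectral gap. Hence $\mathsf T_j$ has norm less than $1$ on functions of mean zero \cite[Proposition G.4.2]{BHV}, and so does $\mathsf T$. Up to twisting there are finitely many possible degrees, so this norm is at most some $\rho<1$ depending only on $q$.

The line summands of the bundles in the support of $\mu$ have degrees $O(d)$. So each point of this support has $\nu$-mass at least $q^{-O(d)}$, and $\|\mu\mathsf T^l-\nu\|_1\le\rho^lq^{O(d)}$ for all $l$. As $\mathsf T$ is a contraction for $\|\cdot\|_1$, taking $l=d^2$ yields
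\[
\|\mu-\nu\|_1\le d^2\|\mu\mathsf T-\mu\|_1+\rho^{d^2}q^{O(d)}\ll q^{-\delta_1d/2}.
\]
The assertion about $a(C)$ follows from Lemma \ref{cartier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ordinary}]
Under \eqref{signature}, all the $E_j$ have degree zero. By Lemma \ref{cartier} and Theorem \ref{main}, we only need the $\nu_j$-mass of the trivial bundle. Let $H$ be $\SL_r$ or $\Sp_r$. Let $n$ run over $2,3,\dots,r$ in the first case and over $2,4,\dots,r$ in the second. These groups have Tamagawa number one \cite{Weil}, which for $\PP^1$ says that
\[
\sum_E\frac1{|\Aut E|}=q^{-\dim H}\prod_n\frac{1}{(1-q^{-n})(1-q^{1-n})},
\]
where $E$ runs over $H$-bundles. The trivial bundle has $|H(\F_q)|=q^{\dim H}\prod_n(1-q^{-n})$ automorphisms, so its mass is $\prod_n(1-q^{1-n})$. There are $\lfloor(m-1)/2\rfloor$ factors $\SL_{p-1}$, and one factor $\Sp_{p-1}$ if $m$ is even. This gives the stated products.
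\end{proof}

\end{document}
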